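# Periodic orbits and exponential mixing for SRB measures of surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an SRB measure of a $C^\infty$ surface diffeomorphism, assuming neither a dominated splitting nor dissipation. Under a nonflatness condition, we prove that the measure mixes exponentially if and only if the unstable exponents of the saddles in its homoclinic class are bounded away from zero. Both properties are equivalent to a gap for the dynamical determinant of the saddles that meet a large Pesin block. Nonflatness holds whenever there is a dominated splitting. It also holds for all orientation-preserving diffeomorphisms outside a set of infinite codimension, and likewise within the area-preserving class.

## 1. Introduction

Let $f$ be a $C^\infty$ diffeomorphism of a closed Riemannian surface $M$, with nonwandering set $\Omega$. A *saddle measure* is an ergodic invariant probability measure $\nu$ with exponents $\lambda^-(\nu)<0<\lambda^+(\nu)$. A *saddle* is a periodic orbit carrying one. Transverse intersections of stable and unstable manifolds divide the saddle measures into *homoclinic classes* [BCS1].

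An *SRB measure* is a saddle measure $\mu$ with entropy $h(\mu)=\lambda^+(\mu)$, or equivalently with absolutely continuous unstable conditional measures [LY]. A class contains at most one. It has a *period* $p$: it is the average of $p$ distinct measures $\mu_i$ that are mixing for $f^p$ [BCS1]. We call $\mu$ *exponentially mixing* if there are $C,\tau>0$ such that, for all Lipschitz $\varphi_1,\varphi_2$ and all $n\in p\mathbb N$,
$$\Big|\int\varphi_1\cdot\varphi_2\circ f^n\,d\mu_i-\int\varphi_1\,d\mu_i\int\varphi_2\,d\mu_i\Big|\le Ce^{-\tau n}\|\varphi_1\|_{\rm Lip}\|\varphi_2\|_{\rm Lip}.\tag{1.1}$$
We ask whether the periodic orbits decide if (1.1) holds.

The *Pesin block* $P=P(\chi,\epsilon,K)$ is the set of points $x$ whose orbit has an invariant splitting into lines $E^s\oplus E^u$ with
$$\|Df^k|_{E^s(f^jx)}\|,\ \|Df^{-k}|_{E^u(f^jx)}\|\le Ke^{-\chi k+\epsilon|j|}\qquad(j\in\mathbb Z,\ k\ge0).$$
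A statement holds *for all large blocks* if it holds for all small $\chi$, all $\epsilon\le\epsilon(\chi)$ and all $K\ge K(\chi,\epsilon)$. Given a class $\mathcal H$, let ${\rm Fix}_Pf^n$ be the set of fixed points of $f^n$ whose orbit belongs to $\mathcal H$ and meets $P$. Put
$$d_P(z,\beta)=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n}\sum_{x\in{\rm Fix}_Pf^n}|\det(Df^n(x)-{\rm Id})|^{-\beta}\Big).\tag{1.2}$$
We say that $d_P$ *has a gap* if it extends holomorphically to a neighbourhood of $\{|z|\le1\}\times\{1\}$, and the zeros of $d_P(\cdot,1)$ in the closed unit disc are simple and of modulus one.

For interval maps one assumes that critical points are not flat. Here is our substitute. Embed $M$ isometrically in a Euclidean space, and call a $C^1$ arc $\gamma$ *straight* if $|\gamma'(y)-\gamma'(y')|\le|\gamma'(y)|/10$ for all $y,y'$.

**Definition 1.1 (Nonflatness).** A $(c,\epsilon,m,N)$-*tangency* consists of an arc $\gamma:[0,1]\to M$, a point $x\in\Omega$ on it, and integers $0<n_\pm\le N$, such that:

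- (F1) the arcs $f^j\circ\gamma$, $-n_-\le j\le n_+$, are straight with speed at most $1$, and $|\gamma'|\ge e^{-\epsilon N/m}$;
- (F2) $\|Df^{n_+}(x)\|\ge e^{cN}$ and $\|Df^{-n_-}(x)\|\ge e^{cN}$;
- (F3) $d(f^jx,x)\le e^{-\sqrt N}$ for at most $m$ of the times $|j|\le N$.

We call $f$ *nonflat* if for every $c>0$ there is $\epsilon>0$ such that, for each $m\ge1$, such tangencies exist for only finitely many $N$.

Such an arc is an approximate saddle connection: it is both stable and unstable, up to an error that is a high power of its length. If $\Omega$ has a dominated splitting and $\epsilon<c$, then (F1) and (F2) force both components of the unit tangent vector at $x$ to be exponentially small. So in that case $f$ is nonflat.

**Theorem A.** *Let $f$ be nonflat, and let $\mu$ be an SRB measure with homoclinic class $\mathcal H$ and period $p$. The following are equivalent.*

1. *$\mu$ is exponentially mixing.*
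2. *The exponents $\lambda^+$ of the saddles of $\mathcal H$ are bounded away from zero.*
3. *For all large blocks $P$ there is $\delta>0$ such that $\nu(P)\ge1/2$ for every $\nu\in\mathcal H$ with $h(\nu)>\lambda^+(\nu)-\delta$.*
4. *For all large blocks $P$, the determinant $d_P$ has a gap.*

*In this case the zeros of $d_P(\cdot,1)$ in the closed unit disc are the $p$-th roots of unity.*

**Theorem B.** *Let $M$ be oriented and carry an area form. There are area-preserving $C^\infty$ diffeomorphisms $h_\omega$, $\omega\in[-1,1]^{\mathbb N}$, all in a prescribed $C^\infty$ neighbourhood of the identity, with the following property. If $(f_a)_{a\in[0,1]^d}$ is a smooth family of orientation-preserving diffeomorphisms, then for almost every $\omega$ the map $h_\omega\circ f_a$ is nonflat for every $a$.*

This is what we mean by infinite codimension. In a typical family, conservative or not, Theorem A applies at all parameters.

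**Corollary C.** *Let $f$ be nonflat, and suppose that the exponents $\lambda^+$ of all its saddles are bounded away from zero. Then $f$ has finitely many SRB measures, of periods $p_1,\dots,p_D$, and each is exponentially mixing. For all large blocks $P$, the determinant (1.2), taken at $\beta=1$ over all saddles meeting $P$, is holomorphic in a disc of radius larger than one. Its zeros in the closed unit disc are those of $\prod_i(1-z^{p_i})$. In particular its order at $1$ is $D$.*

Baladi, Pujals and Sambarino [BPS, Conjecture B] proposed, for analytic surface diffeomorphisms with dominated splitting, that the determinant counts SRB measures and that its gap reflects exponential mixing. Their model was the theory of interval maps. There, the equivalence of (1) and (2) comes from Nowicki–Sands [NS] and Rivera-Letelier [RL], and the link with zeta functions from [KN, Ke].

On surfaces, exponential mixing of SRB measures is known under additional structure: Young towers [You], Benedicks–Carleson parameters [BY], a mostly contracting direction [Ca, Do], or expansion on average [COSY]. It can fail [LM]. Buzzi, Crovisier and Sarig [BCS3] introduced *strong positive recurrence*, of which (3) is a form. They showed that it implies exponential mixing, and verified it for measures of maximal entropy. See [LuY] for other potentials and [LT] for the unweighted zeta function. Theorem A identifies the extra hypothesis that SRB measures need. By [BCS3], it also shows that (1.1) alone implies large deviations and the almost sure invariance principle.

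The main implication is $(2)\Rightarrow(3)$. A measure with $h$ close to $\lambda^+$ may spend much of its time in long stretches without net expansion, the neutral blocks of [BCS2]. We want to close such a stretch into a saddle with small exponent. Pesin theory cannot do this, because the stretch may contain tangencies of any depth.

Section 2 gives probabilistic estimates on unstable curves. In Section 3 we use them, with nonflatness, to show that a typical stretch acts on a ball of subexponentially small radius with subexponential $C^2$ norm. In Section 4 we count each stretch as a single step and obtain a closing lemma. Section 5 completes the proofs of Theorem A and Corollary C. Theorem B is proved in the appendix, by a positivity property of the Melnikov sum that rules out cancellation between repeated visits of an arc.

Two questions remain open here. We do not know whether nonflatness can be dropped, or whether all Hénon maps are nonflat. Nor do we treat the determinant over all hyperbolic orbits, or its zeros far from the unit disc.

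## 2. Subdividing unstable curves

### 2.A Algebraic approximation

Fix $\Lambda\ge1$ with $\|Df^{\pm1}\|\le e^\Lambda$. For a unit vector $v\in T_xM$ put
$$x_j=f^jx,\qquad g(j)=\log|Df^jv|,\qquad\sigma(j)=\log|\det Df^j(x)|-g(j).$$
Both functions are $\Lambda$-Lipschitz. The derivative is triangular in orthonormal frames adapted to the vectors $Df^jv$. Hence, with $i$ running between $u$ and $w$,
$$\|Df^{w-u}(x_u)\|\le C(1+|w-u|)\max_i e^{\sigma(i)-\sigma(u)+g(w)-g(i)}.\tag{2.1}$$

We use the following facts on semialgebraic sets of bounded complexity [YC]. They have boundedly many components. Their components, boundaries, projections and suitable sections have bounded complexity. In a cube of side $r$, two points of a component are joined inside it by a path of length $O(r)$, and a $k$-dimensional set has volume $O(r^k)$.

**Lemma 2.1.** *Let $F$ be a smooth self-map of a compact manifold, with $\|DF\|\le e^\Lambda$. Given $\eta,K>0$ there is $D$ such that the following holds for large $N$, with $T=\lfloor\eta N/4\Lambda\rfloor$. For any points $z_0,z_1,\dots$ and any $n\le N$, on the set*
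$$\{x: d(F^{iT}x,z_i)\le e^{-\eta N}\text{ for }0\le iT<n\}$$
*the $2$-jet of $F^n$ is, in charts, within $e^{-KN}$ of the $2$-jet of a polynomial of degree at most $D$. This is uniform for $F$ in a $C^\infty$-bounded set.*

*Proof.* For $j\le T$ we have $\|D^qF^j\|\le C_qe^{2q\Lambda T}\le C_qe^{q\eta N/2}$. So on $B(z_i,2e^{-\eta N})$ the Taylor polynomial of degree $q$ approximates $F^j$ in $C^2$ within $C_qe^{-(q-3)\eta N/2}$. Compose these boundedly many polynomials. The errors are amplified by at most $e^{CN}$, with $C$ independent of $q$. Take $q$ large. ∎

**Lemma 2.2 (Cells).** *Let $0<\theta<\theta'$. For large $m$ and all $n\le m$, the set $\{x:\|Df^j(x)\|\le e^{\theta m},\ 0\le j\le n\}$ is covered by at most $e^{2\theta'm}$ sets $A$, called cells, such that for $0\le j\le n$ and $0<r<1$:*

- *(a) ${\rm diam}\,f^jA\le1/m$;*
- *(b) if $B(x,2r)\subset A$, the first two derivatives of $f^j$ on $B(x,r)$ are at most $e^{\theta'm}/r$;*
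- *(c) $\partial A$ is covered by $C/r$ balls of radius $r$, where $C=C(\theta,\theta')$.*

*The same holds for $f^{-1}$.*

*Proof.* Put $\eta=(\theta'-\theta)/3$, take $T$ as in Lemma 2.1 with $N=m$, and start from squares of side $e^{-(\theta+2\eta)m}$.

Suppose that $A$ is a connected semialgebraic subset of a square, of bounded complexity, on which $\|Df^{lT}\|\le Ce^{\theta m}$ for $l\le i$. Short paths in $A$ give ${\rm diam}\,f^{lT}A\le e^{-\eta m}$ for $l\le i$. By Lemma 2.1, $f^{(i+1)T}$ is approximated on $A$ by a polynomial $R$ of bounded degree. Replace $A$ by the components of $\{x\in A:\|DR(x)\|\le C'e^{\theta m}\}$, where $C'$ is large enough that no point of the given set is lost.

After boundedly many steps, each square has produced boundedly many cells. On each cell, every $f^j$ with $j\le n$ is close to a polynomial of bounded degree and has derivative at most $e^{(\theta+\eta)m}$. This gives (a), and (b) follows from Markov's inequality. Finally, $\partial A$ has bounded length and boundedly many components, which gives (c). ∎

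### 2.B A tree of intervals

The next lemma is a variant of the reparametrisations of Yomdin [Yom] and Burguet [Bur]. An immersed arc $\gamma:I\to M$ is *$r$-bounded* if $|I|^{q-1}\sup|\gamma^{(q)}|\le\inf|\gamma'|/10$ for $2\le q\le r$. Such an arc is straight, and its subarcs are $r$-bounded.

**Lemma 2.3.** *For $0<\delta<1/2$ there are $r$, $C$ and $0<\rho<1$ as follows. Let $\gamma:[0,1]\to M$ be $r$-bounded with speed at most $\rho$, and put $\gamma_t=f^t\circ\gamma$. There are successively finer partitions $\mathcal I_t$ of $[0,1]$ into at most $Ce^{2\Lambda t}$ intervals with the properties below, where $I_t(y)\in\mathcal I_t$ is the interval containing $y$.*

- *(a) For $I\in\mathcal I_t$ and $0\le j\le t$, the arc $\gamma_j|_I$ is $r$-bounded and $|I|\sup_I|\gamma_j'|\le\rho$.*
- *(b) $\log(|I_{t-1}|/|I_t|)=Y_t+Z_t$, where $Y_t,Z_t\ge0$ are constant on the elements of $\mathcal I_t$ and*
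$$\int_0^1e^{Y_1+\dots+Y_t}dy\le Ce^{\delta t},\qquad Z_{u+1}+\dots+Z_{u+m}\le\tfrac32\Lambda m+C.$$
*If $Z_t(y)>0$, then $|I_t(y)||\gamma_t'(y)|\ge1/C$.*
- *(c) Given $I\in\mathcal I_u$ and points $z_j$, at most $Ce^{\delta m}$ elements of $\mathcal I_{u+m}$ in $I$ contain a parameter $y$ with $d(\gamma_j(y),z_j)\le2\rho$ for all $u\le j\le u+m$.*

*Proof.* Choose $r$ with $2\Lambda/(r-1)<\delta/2$, then $T$ large, then $\rho$ small. We subdivide only when passing from a time $u\in T\mathbb N$ to $u+1$.

Rescale $I\in\mathcal I_u$ to unit length, and let $\upsilon\le\rho$ be the maximal speed of $\gamma_u$ on it. For $1\le j\le T$, the function $\zeta=\gamma_{u+j}'$ satisfies
$$|\zeta|\ge e^{-\Lambda T}\upsilon/2,\qquad|\zeta^{(r-1)}|\le e^{\Lambda T}\upsilon/10+O_{r,T}(\upsilon^2)\le e^{\Lambda T}\upsilon.$$
Cut $I$ into $O(e^{\delta T/2})$ equal intervals, so that on each of them, after rescaling, $\zeta$ is within $\inf|\zeta|/100$ of a polynomial $R$ of degree $r-2$ in $C^{r-1}$. Cut again where $|R|$ crosses a power of $2$. This takes $O_r(T)$ cuts per interval. By Markov's inequality, a further division into $O_r(1)$ equal parts makes $\gamma_{u+j}$ $r$-bounded. The common refinement over $j\le T$ has at most $e^{\delta T}/100$ pieces $J$.

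Divide each $J$ into the least number $n_J\le2e^{\Lambda T}$ of equal parts for which (a) holds up to time $u+T$. Put $Y_{u+1}=\log(|I|/|J|)$ and $Z_{u+1}=\log n_J$. The mean of $e^{Y_{u+1}}$ on $I$ is the number of pieces. If $n_J>1$, then at some time in $(u,u+T]$ all parts of $J$ have images of length at least $\rho/4$. This proves (b). At that time at most $100$ of these images meet a ball of radius $2\rho$, which proves (c). ∎

### 2.C Three tests

A *test* assigns a set $E\subset I$ to each $I\in\mathcal I_u$ and each $m\ge1$. The time interval $[u,u+m]$ is *exceptional* for $y$ if $I_{u+m}(y)$ lies in the set assigned to $I_u(y)$ and $m$. We use three families of tests, indexed by positive rationals $\theta$ and $\theta_0$.

- **(T1)** $E$ is the union of the $I'\in\mathcal I_{u+m}$ with $|I'|\le e^{-(2\theta_0+\theta)m}|I|$ that contain a $y$ with $\|Df^{-j}(\gamma_{u+m}(y))\|\le e^{\theta_0m}$ for $0\le j\le m$.
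- **(T2)** $E$ is the union of the $I'\in\mathcal I_{u+m}$ with $|I'|\le e^{-\theta m}|I|$ that contain a $y$ with $d(\gamma_u(y),\gamma_{u-i}(y))\le e^{-2\Lambda m}$ for some $1\le i\le\min(u,m^3)$.
- **(T3)** $E$ is the set of $y\in I$ for which there are $l,n\le m$ with
$$|I||\gamma_{u+l}'(y)|\ge e^{\theta m}\quad\text{and}\quad d(\gamma_{u+l}(y),\Gamma_{m,n})\le3e^{-2\Lambda l}.$$
Here $\Gamma_{m,n}$ is the union of the boundaries of the cells of Lemma 2.2 for the pair $(\theta/16,\theta/8)$.

**Lemma 2.4.** *If $\delta\le\theta/8$, each test satisfies $|E|\le e^{-\theta m/2}|I|$ for large $m$, uniformly in $\gamma$ and $I$.*

*Proof.* For (T1), Lemma 2.2 for $f^{-1}$ gives $e^{(2\theta_0+\theta/4)m}$ cells. By Lemma 2.3(c), each accounts for at most $Ce^{\delta m}$ intervals $I'$.

For (T2), fix $i$ and $y_0\in I$. During $[u,u+m]$ the orbit of $y$ stays within $2\rho$ of the periodic continuation of $\gamma_{u-i+1}(y_0),\dots,\gamma_u(y_0)$. So there are at most $Cm^3e^{\delta m}$ intervals $I'$.

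For (T3), fix $l,n$ and put $r_l=e^{-2\Lambda l}$. The first condition forces $l\ge\theta m/\Lambda$. The $3r_l$-neighbourhood of $\Gamma_{m,n}$ is covered by $Ce^{\theta m/4}/r_l$ balls of radius $r_l$. The first $l$ backward images of such a ball are smaller than $\rho$. Hence it is met by at most $Ce^{\delta m}$ arcs $\gamma_{u+l}(I')$, $I'\in\mathcal I_{u+l}$. By straightness each contributes at most $Cr_le^{-\theta m}|I|$ to $|E|$. Sum over the balls and over $l,n$. ∎

Write $\dim\nu=h(\nu)/\lambda^+(\nu)$.

**Lemma 2.5.** *Fix $\delta$ and finitely many tests with $\theta\ge8\delta$. There are $m_0$ and $\delta'>0$ as follows. If $\nu$ is a saddle measure with $\dim\nu>1-\delta'$, then there are an arc $\gamma$ in an unstable manifold and a parameter $y$, with $\gamma(y)$ in any prescribed set of full measure, such that*
$$\limsup_{n\to\infty}\frac1n\sum_{t\le n}\big(Y_t(y)+1_{\mathcal E}(t)\big)\le4\delta.$$
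*Here $\mathcal E$ is the union of the exceptional intervals of length at least $m_0$.*

*Proof.* Let $B_n$ be the set of $y$ for which either $Y_1+\dots+Y_n>2\delta n$, or the exceptional intervals in $[0,n]$ of length at least $m_0$ cover more than $\delta n$ times. The first event has Lebesgue measure at most $Ce^{-\delta n}$.

In the second event, a disjoint family of exceptional intervals has total length at least $\delta n/3$. By Lemma 2.4 and successive conditioning, a given family has probability at most $e^{-\theta\delta n/6}$, where $\theta$ is the least of the parameters. For large $m_0$ there are at most $Ce^{\theta\delta n/12}$ families, counting the choice of a test for each interval. Thus $|B_n|$ decays exponentially, at a rate independent of $\gamma$.

The unstable conditional measures of $\nu$ have exact dimension $\dim\nu$ [LY]. Restricting one of them, we get an arc $\gamma$ as in Lemma 2.3 and a nonzero measure $\mathfrak m$ on $[0,1]$, carried by the prescribed points, with $\mathfrak m(I)\le C|I|^{1-\delta'}$. Since $B_n$ is a union of elements of $\mathcal I_n$, Hölder's inequality gives
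$$\mathfrak m(B_n)\le C|B_n|^{1-\delta'}e^{2\Lambda\delta'n}.$$
This is summable for small $\delta'$. Take $y$ lying in finitely many $B_n$. For large $n$, an exceptional interval that starts before $n$ then ends before $2n$, and the bound follows. ∎

## 3. Measures of almost full unstable dimension

### 3.A Anchors and links

For a typical point $x$ of a saddle measure $\nu$, define $g$ and $\sigma$ with $v\in E^u(x)$, and put
$$G(j)=\sup_{i\le j}g(i),\qquad\psi=\sigma+G/3,\qquad\Delta(x)=G(0)-G(-1)\in[0,\Lambda].$$
Then $G(j)-G(j-1)=\Delta(f^jx)$ and $\int\Delta\,d\nu=\lambda^+(\nu)$. Thus $G$ is a clock that stops during neutral stretches.

Let $0<\eta<1$. Call $x$ an *$\eta$-anchor* if $G(w)-G(u)\ge\eta(w-u)$ whenever $u<0\le w$. For an anchor,
$$G(0)=g(0)=0,\qquad|G(j)|\ge\eta|j|-\Lambda.\tag{3.1}$$
The other times of an orbit are covered by intervals on which $\Delta$ has mean less than $\eta$. Passing to subcovers of multiplicity two, we get from the ergodic theorem
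$$\int_{\text{non-anchors}}\Delta\,d\nu\le2\eta.\tag{3.2}$$

A pair of times $u<w$ is a *link of cost $q$* if:

- (L1) $20\le G(w)-G(u)$ and $G(w)-g(u)\le q$;
- (L2) on $B(x_u,e^{-q})$, the first two derivatives of $f^j$ are at most $e^q$, for $0\le j\le w-u$;
- (L3) $\psi(j)\le\psi(u)+q$ for all $j\ge u$.

An $\eta$-anchor is *$(\eta,C)$-regular* if every $w\in\mathbb Z$ is the end of a link of cost $C+10^{-4}\eta|w|$.

**Proposition 3.1.** *Let $f$ be nonflat and let $\eta,\kappa>0$. There are $C$ and $\delta_0>0$ such that, for every saddle measure $\nu$ with $\dim\nu>1-\delta_0$, the $\eta$-anchors that are not $(\eta,C)$-regular have measure at most $\kappa$.*

### 3.B Proof of Proposition 3.1

**Step 0: reduction to one scale.** Put $K_0=28\Lambda^2/\eta^2$. An anchor *satisfies $W(w)$* if two conditions hold. First, some $u<w$ satisfies (L1)–(L3) with $q=10^{-4}\eta|w|$, where (L3) is required only for $j\le K_0|w|$. Second, $\psi(w)\le-\eta w/7$ if $w>0$.

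Suppose that $W(w)$ holds for all $|w|\ge s_0$. For such $w$, (L1) and (3.1) give $|u|\le3\Lambda|w|/\eta$. Hence for $j\ge K_0|w|$,
$$\psi(j)\le-4\Lambda^2|w|/\eta\le\psi(u),$$
so $(u,w)$ is a link. For $|w|<s_0$, take the last $u$ with $g(u)=G(u)\le G(w)-20$. It is bounded by (3.1), so $(u,w)$ is a link of bounded cost. Thus the anchor is $(\eta,C)$-regular with $C=C(\eta,s_0)$.

Suppose the proposition is false. Then for every $s_0$ there are measures $\nu$, with $\dim\nu$ arbitrarily close to $1$, and numbers $s_1$, such that the set $X$ of anchors violating $W(w)$ for some $s_0\le|w|\le s_1$ has $\nu(X)>\kappa$.

**Step 1: passing to a limit.** Enumerate the tests. At stage $k$, apply Lemma 2.5 to the first $k$ tests, with $\delta=\delta_k\to0$. Choose $s_0$ much larger than all constants of this stage, and then $\nu$ and $X$ as above.

The orbit of $\gamma(y)$ visits $X$ with frequency larger than $\kappa$. By the maximal inequality, there are arbitrarily late visits $t$ with
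$$\sum_{|j-t|\le n}\big(Y_j+1_{\mathcal E}(j)\big)\le C\delta_kn/\kappa\qquad(1\le n<t).\tag{3.3}$$
Take such a $t>ks_1$ as the new origin of time. We keep the notation $\gamma_j,I_j,Y_j,Z_j$ with shifted indices. We obtain a sequence of anchors, each violating $W(w)$ for some $w$, with $s=|w|\to\infty$. Below, $o(s)$ refers to this sequence, and we omit integer parts.

Along a subsequence $w/s=b_0\in\{\pm1\}$ is constant, and the functions $g(s\,\cdot)/s$, $G(s\,\cdot)/s$, $\sigma(s\,\cdot)/s$ converge locally uniformly to Lipschitz functions $\bar g\le\bar G$ and $\bar\sigma$. Put
$$S=\{a\in\mathbb R:\bar G(u)<\bar G(a)\text{ for all }u<a\}.$$
This set carries the measure $d\bar G$, and $\bar g=\bar G$ on it. By (3.1), $0\in S$ and the level sets of $\bar G$ are compact.

Put $\Theta(j)=-\log(|I_j||\gamma_0'(y)|)$. For $i\le j$, the arc $\gamma_i(I_j)$ has length $e^{g(i)-\Theta(j)}$ up to a factor $2$. We claim that
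$$\Theta(j)=G(j)+o(s)\qquad\text{for }j=O(s).\tag{3.4}$$
The lower bound follows from Lemma 2.3(a). For the upper bound, let $i\le j$ be the last time with $Z_i>0$. It exists if the visit $t$ was late enough, because $\lambda^+(\nu)\ge\eta>4\delta_k$. By Lemma 2.3(b) and (3.3),
$$-\Lambda|j|-1\le\Theta(j)\le g(i)+o(s+|i|).$$
With (3.1) this gives first $i=O(s)$, and then (3.4).

By (3.3), no interval of length comparable to $s$ at distance $O(s)$ from the origin is exceptional for a fixed test, once $k$ is large.

**Step 2: two consequences of the tests.** From (T1) and (3.4) we get a local form of Ruelle's inequality. For $u<a$,
$$\liminf\frac1s\log\max_{0\le j\le(a-u)s}\|Df^{-j}(x_{as})\|\ge\tfrac12\big(\bar G(a)-\bar G(u)\big).\tag{3.5}$$

Next let $N$ be a fixed multiple of $s$. Let $U$ be the set of times $u$ with $d(x_u,x_{u-i})>2e^{-\sqrt N}$ for all $1\le i\le N$. For every open $O\subset\mathbb R$ we claim
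$$\liminf\frac1s\#(U\cap sO)\ge\frac{d\bar G(O)}{2\Lambda}.\tag{3.6}$$
We may assume that $O$ is a bounded interval. Put $m=\sqrt N/3\Lambda$, and give the time $u$ the weight $\min\{2\Lambda,(\Theta(u+m)-\Theta(u))/m\}$. By Lemma 2.3(b), the truncation removes at most a sum of $Y_j$, which is $o(s)$. So the total weight of $sO$ is $d\bar G(O)s+o(s)$.

If $u\notin U$, then either its weight is at most $\theta$, or $[u,u+m]$ is exceptional for (T2). The second case occurs $o(s)$ times. Since $\theta$ is arbitrary, (3.6) follows.

**Step 3: derivatives do not grow on neutral stretches.** We claim that if $a\in S$, $b\ge a$ and $\bar G(b)=\bar G(a)$, then
$$\max_{0\le n\le(b-a)s}\|Df^n(x_{as})\|\le e^{o(s)}.\tag{3.7}$$
Otherwise, along a subsequence, the maximum exceeds $e^{2c_1s}$ for some $c_1>0$. After decreasing $c_1$, (3.5) also gives $n'\le s$ with $\|Df^{-n'}(x_{as})\|\ge e^{2c_1s}$. Put
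$$N=(b-a+1)s,\qquad c=c_1/(b-a+1),\qquad J=(a-c_1/\Lambda,a).$$
For $u\in sJ$, condition (F2) holds at $x_u$, with $u+n_+\le bs$. The arc $\gamma_u|_{I_{bs}}$, rescaled to $[0,1]$, satisfies the first part of (F1). Let $\epsilon$ be given by nonflatness for this $c$. We look for a time $u$ at which this arc is long and is rarely revisited.

Let $m(u)$ be the number of $|j|\le N$ with $d(x_{u+j},x_u)\le e^{-\sqrt N}$. The points $x_u$, $u\in U\cap sJ$, are $2e^{-\sqrt N}$-separated. Hence
$$\sum_{u\in U\cap sJ}m(u)\le3N.\tag{3.8}$$
The open sets
$$O_i=\{t\in J:2^{-i-1}<\bar G(a)-\bar g(t)<2^{-i}\}$$
are disjoint. Since $a\in S$, we have $d\bar G(O_i)=2^{-i-1}$ for all $i\ge i_0$. By (3.6), $U\cap sO_i$ eventually has at least $2^{-i}s/5\Lambda$ elements.

If $m(u)>\epsilon2^{i-1}$ on $U\cap sO_i$ for all $i_0\le i\le i_1$, then the sum (3.8) is at least $(i_1-i_0)\epsilon s/10\Lambda$. This is impossible for a large fixed $i_1$. So there are $i\le i_1$ and $u\in sO_i$ with $m(u)\le\epsilon2^{i-1}$. By (3.4), the rescaled arc at time $u$ has speed at least
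$$e^{-2^{1-i}s}\ge e^{-\epsilon N/m(u)}.$$
Since $m(u)$ is bounded, this contradicts nonflatness. So (3.7) holds.

**Step 4: transverse contraction.** We claim that
$$(\bar\sigma+\bar G/2)(b)\le(\bar\sigma+\bar G/2)(u)\qquad(u\in S,\ b\ge u).\tag{3.9}$$
If $a\in S$ and $\bar G$ is constant on $[a,b]$, then (3.7) gives $\bar\sigma(b)\le\bar\sigma(a)$. It remains to show that $\bar\sigma'\le-\bar G'/2$ at every $a\in S$ where $\bar g,\bar G,\bar\sigma$ are differentiable.

At such a point $(\bar G-\bar g)'(a)=0$. For $0\le t\le t'$ we have $\bar g(a-t')\le\bar G(a-t)$. So (2.1) and (3.5) give, for small $h>0$,
$$0<\bar G(a)-\bar G(a-h)\le2\max_{0\le t\le h}\big[\bar\sigma(a-t)-\bar\sigma(a)+(\bar G-\bar g)(a-t)\big].$$
The bracket equals $-\bar\sigma'(a)t+o(t)$. Positivity excludes $\bar\sigma'(a)>0$. Letting $h\to0$ then gives $\bar G'(a)\le-2\bar\sigma'(a)$.

**Step 5: the link.** Let $a\in S$ be the least point with $\bar G(a)=\bar G(b_0)$. Choose $u\in S$ with $u<a$ and $h=a-u$ so small that $8\Lambda h<10^{-4}\eta$. Then (L1) holds for the pair $(us,w)$. The conditions on $\psi$ in $W(w)$ follow from (3.9), applied at $u$ and at $0$.

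For (L2), choose $K_1$ with $u+K_1\ge b_0$ and $\bar G(u+K_1)\ge\bar G(a)+3\Lambda h$. Then choose a rational $\theta>0$ with $\theta K_1<\bar G(a)-\bar G(u)$. Apply (T3) at time $us$, with
$$m=K_1s,\qquad l=hs,\qquad n=(b_0-a)s,\qquad r=e^{-2\Lambda l}.$$
By (3.4), the first condition of (T3) holds on $I_{us+m}$, and $\gamma_{as}(I_{us+m})$ is shorter than $r$. The interval $[us,us+m]$ is not exceptional, so $d(x_{as},\Gamma_{m,n})>2r$.

By (3.7) the point $x_{as}$ lies in a cell, which must therefore contain $B(x_{as},2r)$. By Lemma 2.2(b), the first two derivatives of $f^j$, $j\le n$, are at most $e^{3\Lambda l}$ on $B(x_{as},r)$. Composing with $f^l$ gives (L2) at time $us$, with cost $8\Lambda l$. Hence $W(w)$ holds for large $k$, a contradiction. ∎

## 4. Closing up neutral stretches

Fix $\eta$ and $C$, and write *regular* for $(\eta,C)$-regular. Constants in this section may depend on $\eta$ and $C$, but not on the measure.

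**Lemma 4.1 (Links are hyperbolic steps).** *There are $n_1$ and charts $\Phi_x:[-2,2]^2\to M$, centred at the regular points and taken from a compact family, as follows. If $x$ and $f^nx$ are regular and $n\ge n_1$, there are times $0=t_0<\dots<t_l=n$ and charts $\Phi_i$ centred at $x_{t_i}$, with $\Phi_0=\Phi_x$ and $\Phi_l=\Phi_{f^nx}$. The maps $F_i=\Phi_{i+1}^{-1}f^{t_{i+1}-t_i}\Phi_i$ satisfy on $[-2,2]^2$*
$$\|DF_i-{\rm diag}(\alpha_i,\alpha_i')\|\le e^{-D_i},\qquad e^{0.9D_i}\le|\alpha_i|\le e^{1.1D_i},\qquad|\alpha_i'|\le e^{-D_i/6},$$
*where $D_i=G(t_{i+1})-G(t_i)\ge20$. Moreover $f^j\Phi_i$ is $1$-Lipschitz for $0\le j\le t_{i+1}-t_i$.*

*Proof.* Choose $n_1$ so that $G(n)\ge20$, and put $H(j)=\min\{G(j),G(n)-G(j)\}$. Each $w\in[0,n]$ is the end of a link $(u,w)$ of cost $C+10^{-4}(H(w)+\Lambda)$, by (3.1) and the regularity of one of the two endpoints. The link ending at a regular time has bounded length, so (L3) holds at regular times with bounded cost.

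Start from $w=n$ and follow links backwards. When $G(u)<20$, replace $u$ by $0$ and stop. At that moment $G(w)$ is bounded, hence so is $w$, and $(0,w)$ is a link of bounded cost. We obtain links $(t_i,t_{i+1})$ of costs $q_i\le C_1+H(t_i)/5000$.

Put $K_i=C_2+H(t_i)/100$ with $C_2$ large, and
$$A_i=G(t_i)-g(t_i),\qquad B_i=\sup_{j\ge t_i}\psi(j)-\psi(t_i).$$
The numbers $q_i,D_i,A_i,B_i$ lie in $[0,K_i/50]$, and $|K_{i+1}-K_i|\le D_i/100$. With a unit vector $e_i\in E^u(x_{t_i})$, define
$$\Phi_i(\xi_1,\xi_2)=\exp_{x_{t_i}}(a_i\xi_1e_i+b_i\xi_2e_i^\perp),\qquad a_i=e^{-10K_i-A_i},\quad b_i=e^{-15K_i-B_i}.$$
The same formula extends $\Phi_i$ beyond the square. The two end charts depend only on their centres, and have $a_i,b_i$ bounded below.

The diagonal entries of the triangular matrix $DF_i(0)$ satisfy
$$\log|\alpha_i|=D_i+10(K_{i+1}-K_i),\qquad\log|\alpha_i'|\le-D_i/3+15(K_{i+1}-K_i).$$
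The inequality holds because $\sup_{j\ge t}\psi(j)$ is nonincreasing in $t$. By (L2), the rest of $DF_i$ is bounded by a constant times
$$e^{2q_i}\big(b_i/a_{i+1}+a_i^2/b_{i+1}\big)\le e^{-4K_i}.$$
The Lipschitz bound also follows from (L2). ∎

**Proposition 4.2.** *Suppose that all saddles of $\mathcal H$ have $\lambda^+\ge\chi_0>0$. There is $C_3$ such that for every $\nu\in\mathcal H$, almost every regular $x$, and every $n\ge0$ with $f^nx$ regular,*
$$\chi_0n\le2G(n)+C_3.\tag{4.1}$$
*Moreover the angle between $E^s(x)$ and $E^u(x)$ is at least $1/C_3$.*

*Proof.* Split the family of charts into finitely many parts $Q$, inside which changes of coordinates are $10^{-3}$-close to the identity in $C^1$. The Hadamard–Perron theorem applies to any sequence of maps $F_i$, with such changes inserted. It gives a unique orbit that stays in the squares, and stable and unstable graphs through it that cross the unit square with slope less than one.

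Suppose that the regular points with chart in $Q$ have positive measure for some $\nu\in\mathcal H$. A typical such point $x$ returns to this set with positive frequency in both directions. Apply Lemma 4.1 between returns. The resulting graphs through $x$ are contracted at least like $e^{-|G|/10}$, forwards and backwards respectively. So they lie in the Pesin manifolds $W^s(x)$ and $W^u(x)$. This gives the bound on the angle.

Closing one return gives a saddle $o_Q$. Its graphs cross those of all typical points of $Q$ transversally, so $o_Q\in\mathcal H$. We fix one such saddle for each of the finitely many parts that occur.

These saddles are homoclinically related. By the inclination lemma, for each pair $Q',Q$ some iterate $f^k$ maps a vertical substrip of the square of $Q'$ onto a horizontal substrip of the square of $Q$, with the same cone conditions.

Now let $x$ and $f^nx$ have charts in $Q$ and $Q'$, with $n\ge n_1$. Follow the maps of Lemma 4.1 by this transition. We obtain a fixed point of $f^{n+k}$, homoclinically related to $o_Q$. Its unstable multiplier is at most $C\prod(|\alpha_i|+2)\le Ce^{2G(n)}$, and at least $e^{\chi_0n}$ by hypothesis. This proves (4.1). ∎

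Let $V(\chi,n_0)$ be the set where $\|Df^{n_0}|_{E^s}\|<e^{-2\chi n_0}$ and $\|Df^{n_0}|_{E^u}\|>e^{2\chi n_0}$.

**Lemma 4.3.** *Given $\chi,\epsilon>0$ there is $\kappa>0$ such that, for each $n_0$ and all large $K$, every saddle measure with $\nu(V(\chi,n_0))>1-\kappa$ has $\nu(P(\chi,\epsilon,K))\ge1/2$.*

*Proof.* By the maximal inequality, there is a set of measure at least $1/2$ on which, for all $j\ge1$, at most $C\kappa j$ of the points $x_{-j},\dots,x_j$ lie outside $V(\chi,n_0)$. On this set,
$$\log\|Df^k|_{E^s(x_j)}\|=\frac1{n_0}\sum_{i=j}^{j+k-1}\log\|Df^{n_0}|_{E^s(x_i)}\|+O(\Lambda n_0)\le-2\chi k+C\Lambda\kappa(|j|+k)+O(\Lambda n_0).$$
The estimate for $E^u$ is the same. ∎

**Proposition 4.4.** *If $f$ is nonflat, then $(2)\Rightarrow(3)$ for every homoclinic class $\mathcal H$, whether or not it contains an SRB measure.*

*Proof.* Let $\chi_0$ be the lower bound in (2). By Katok's approximation by homoclinically related saddles [Ka, BCS1], $\lambda^+\ge\chi_0$ on all of $\mathcal H$. So $\dim\nu$ is close to $1$ when $\lambda^+(\nu)-h(\nu)$ is small.

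Fix $\eta<\chi_0/3$. By Proposition 3.1 and (3.2), there is $C$ such that, for these measures, the integral of $\Delta$ over the nonregular points is at most $3\eta$. In particular regular points have positive measure.

Consider two consecutive regular times of a typical orbit, at distance $n$. If $n$ exceeds a constant $L$, then (4.1) shows that $n$ is at most $4/\chi_0$ times the sum of $\Delta$ over the nonregular times between them. Hence the set $R$ of points within $L$ iterates of a regular point satisfies
$$\nu(R)\ge1-12\eta/\chi_0.$$

If $x$ and $f^nx$ lie in $R$, then (4.1) and (L3) give
$$g(n)\ge\chi_0n/2-O(1),\qquad\sigma(n)\le-\chi_0n/6+O(1).$$
The angles at both ends are bounded below, so $\|Df^n|_{E^s}\|=O(e^{\sigma(n)})$. Thus for $\chi\le\chi_0/14$ and a large $n_0$, independent of $\nu$, we have $\nu(V(\chi,n_0))\ge1-24\eta/\chi_0$. Choose $\eta$ small and apply Lemma 4.3. ∎

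## 5. Mixing and the determinant

### 5.A Equivalence of (1), (2) and (3)

We use [BCS3, Theorem G and §1.6] for the geometric potential $-\log\|Df|_{E^u}\|$. It says the following. Suppose that, for some $\chi$ and every $\epsilon$, a block $P(\chi,\epsilon,K)$ has measure bounded below for all $\nu\in\mathcal H$ with $h-\lambda^+$ close to its supremum on $\mathcal H$. Then this supremum is attained by a unique measure, and that measure satisfies (1.1).

By Ruelle's inequality the supremum is at most $0$, so an SRB measure attains it. Hence $(3)\Rightarrow(1)$. Proposition 4.4 gives $(2)\Rightarrow(3)$.

*Proof of $(1)\Rightarrow(2)$.* Take a saddle in $\mathcal H$, with unstable exponent $\lambda$. Near one of its points, choose coordinates in which the local stable and unstable manifolds are $\{\xi_1=0\}$ and $\{\xi_2=0\}$. For a large common multiple $q$ of its period and of $p$, we have near the origin
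$$|\xi_1\circ f^q|\le e^{2\lambda q}|\xi_1|,\qquad|\xi_2\circ f^q|\le|\xi_2|/2.$$
Fix a small $r_0$ and put $m(r)=\mu\{|\xi_1|\le r,\ |\xi_2|\le r_0\}$. Since $\mu$ has no atoms, $m(r)\to0$ as $r\to0$. A set of unstable leaves of positive measure crosses the stable manifold transversally, and their conditional densities are positive. Hence $m(r)\ge cr$.

Apply (1.1) to a bump function equal to $1$ on this rectangle and supported in the doubled rectangle. For $n\in q\mathbb N$ we get
$$m(re^{-2\lambda n})\le p\,m(Cr)^2+Cr^{-2}e^{-\tau n}.$$
Take $n=4\tau^{-1}\log(1/r)+O(1)$, so that the last term is $O(r^2)$. If $\lambda<\tau/8$, there is $1<\alpha<2$ with $m(r^\alpha)\le Cm(r)^2$ for small $r$. Iterating gives $m(r^{\alpha^k})\le e^{-c2^k}$, which contradicts $m(r)\ge cr$. So $\lambda\ge\tau/8$. ∎

### 5.B The gap

We recall the coding of a class $\mathcal H$. For each $\chi>0$ there are an irreducible, locally compact Markov shift $\Sigma$ and a Hölder semiconjugacy $\pi:\Sigma\to M$ with the following properties.

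- **(S1)** The fields $E^s,E^u$ lift to Hölder maps. Ergodic measures on $\Sigma$ project to measures of $\mathcal H$ with the same entropy. Each $\nu\in\mathcal H$ with $|\lambda^\pm(\nu)|\ge\chi$ has an ergodic lift, which is periodic if $\nu$ is [Sa, BCS1].
- **(S2)** For $\epsilon\le\epsilon_0(f,\chi)$ and each $K$, there is a finite set $A$ of symbols such that the sequences in $\pi^{-1}P(\chi,\epsilon,K)$ have zeroth symbol in $A$, outside a set that is null for all invariant measures. This is the bornological property of [BCS3].
- **(S3)** There is a symbol $w$ such that $\pi$ is injective on the recurrent sequences containing $w$.

Property (S3) is obtained from [Buz, §§3–5]. One passes to an irreducible Bowen quotient of degree one and recodes a magic word as a symbol. The Bowen relation is locally finite, so (S1) and (S2) persist.

Let $\phi$ be the lift of the geometric potential, and $\phi_n$ its Birkhoff sums. The *weight* of a path of length $n$ is the supremum of $e^{\phi_n}$ on its cylinder.

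Each point of $P\cap{\rm Fix}_Pf^n$ has a lift that begins with a path of length $n$ from $A$ to $A$. For small $\epsilon$, each path arises from boundedly many points. Indeed, if two lifts agree on $[-L,n+L]$, the two orbits are within $Ce^{-c(L+\min(j,n-j))}$ at time $j\in[0,n]$. For a large fixed $L$ they then stay in each other's Pesin charts, so they coincide [Ka]. We can therefore bound sums over ${\rm Fix}_Pf^n$ by $Cn$ times sums over paths.

*Proof of $(3)\Rightarrow(4)$.* Take $2\chi<|\lambda^\pm(\mu)|$, so that $\phi$ has pressure zero. By (3) and (S2), measures of almost maximal pressure give mass at least $1/2$ to a fixed finite set of symbols. Hence $\phi$ is strongly positively recurrent [BCS3]. This has three consequences [CS].

- The equilibrium state is unique and has full support. It projects to $\mu$.
- The first-return loops at $w$ of length $n$ have exponentially small total weight.
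- The pressure is differentiable at $\phi$ in every bounded Hölder direction.

Fix a finite union of cylinders. By the third property and Chebyshev's inequality, paths from $A\cup\{w\}$ to itself whose frequency of visits to this union differs from its equilibrium measure by a fixed amount have exponentially small total weight.

We apply this twice. Applied to the cylinder of $w$, it shows that the points of ${\rm Fix}_Pf^n$ with no periodic lift through $w$ have exponentially small weight. Next take $\kappa$ from Lemma 4.3 and $n_0$ with $\mu(V(\chi,n_0))>1-\kappa/2$, and apply it to a large finite union of cylinders in the open lift of $V(\chi,n_0)$. This shows that, for large $K$, the periodic sequences through $w$ whose projected orbit misses $P$ have exponentially small weight.

On ${\rm Fix}_Pf^n$ we have $|\det(Df^n-{\rm Id})|^{-1}=e^{\phi_n}(1+O(e^{-\chi n}))$. Moving $\beta$ changes weights by at most $Ce^{\Lambda|\beta-1|n}$. By (S3), it follows that near $\{|z|\le1\}\times\{1\}$ the function $d_P$ differs by a nonvanishing holomorphic factor from
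$$d_w(z,\beta)=\exp\Big(-\sum_{j\ge1}T_j/j\Big),\qquad T_j=\sum_{\alpha\in\mathcal A^j}(\mathcal L^j1_\alpha)(\alpha^\infty).$$
Here $\mathcal A$ is the set of first-return loops at $w$, and $|a|$ is the length of a loop. We have replaced $\phi$ by a cohomologous one-sided potential, and
$$\mathcal L\varphi(x)=\sum_{a\in\mathcal A}z^{|a|}e^{\beta\phi_{|a|}(ax)}\varphi(ax).$$
The operator $\mathcal L=\mathcal L_{z,\beta}$ acts on bounded Hölder functions on $\mathcal A^{\mathbb N}$. It is holomorphic in $(z,\beta)$ near $\{|z|\le1\}\times\{1\}$.

By [AD], $\mathcal L_{1,1}$ has the simple eigenvalue $1$ and a spectral gap. For $|z_0|=1$, either $\mathcal L_{z_0,1}$ has spectral radius less than one, or $z_0^{|a|}$ is a constant $\zeta$. In the second case $\mathcal L_{z_0z,\beta}=\zeta\mathcal L_{z,\beta}$.

To pass to $T_j$ we use Ruelle's telescoping [Ru]. For $\alpha\in\mathcal A^k$, let $\alpha'$ be $\alpha$ without its last letter, and put $\ell_\alpha(\varphi)=\varphi(\alpha^\infty)-\varphi(\alpha'^\infty)$. The second term is omitted when $k=1$. Then
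$$T_j=\sum_{k=1}^j\sum_{\alpha\in\mathcal A^k}\ell_\alpha\big(\mathcal L^{j-k}(\mathcal L^k1_\alpha)\big).$$
There is $\vartheta<1$ with $\|\ell_\alpha\|\le C\vartheta^k$, and $\sum_\alpha\|\mathcal L^k1_\alpha\|\le C\vartheta^{-k/3}$ near $(z_0,1)$. So in the first case $T_j$ decays exponentially near $(z_0,1)$.

Near $(1,1)$, let $\lambda(z,\beta)$ be the leading eigenvalue. The same formula gives $T_j=c\lambda^j+O(\vartheta_1^j)$, with $\vartheta_1<1$ and $c$ holomorphic. For real parameters the eigenprojection is $\varphi_0\otimes\mathfrak m$, where $\mathfrak m$ is a measure, and
$$c=\lim_k\sum_{\alpha\in\mathcal A^k}\mathfrak m(\alpha)\varphi_0(\alpha^\infty)=\mathfrak m(\varphi_0)=1.$$
Hence $c\equiv1$, and $d_w$ is $1-\lambda$ times a nonvanishing holomorphic function.

The derivative $\partial_z\lambda(1,1)$ is the mean return time, which is positive. Thus $d_P$ has a gap, with zeros where $z^{|a|}=1$ for all $a$. By (S3), $\pi$ is an isomorphism between the equilibrium state and $\mu$, so the greatest common divisor of the lengths $|a|$ is $p$. ∎

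*Proof of $(4)\Rightarrow(2)$.* Choose a block with a gap such that $2\chi<|\lambda^\pm(\mu)|$ and such that Lemma 4.3 applies with an $n_0$ satisfying $\mu(V(\chi,n_0))>1-\kappa/4$. For real $\beta$, let $e^{-Q(\beta)}$ be the radius of convergence of the series in (1.2).

Let $o$ be a saddle of $\mathcal H$, and take a coding to which both $o$ and $\mu$ lift. For infinitely many $n$ there are $e^{h(\mu)n-o(n)}$ loops at $w$ of length $n$, with $\phi_n=-\lambda^+(\mu)n+o(n)$, that visit a fixed finite union of cylinders over $V(\chi,n_0)$ with frequency above $1-\kappa/2$.

For $t\in\{0,\kappa/4\}$, append a loop that follows $o$ for a fraction $t$ of the total time. By (S3) and Lemma 4.3 we obtain distinct periodic points whose orbits meet $P$. Therefore
$$Q(\beta)\ge(1-t)(1-\beta)\lambda^+(\mu)-t\beta\lambda^+(o).\tag{5.1}$$

The case $t=0$ and the gap give $Q(1)=0$. By Pringsheim's theorem, $e^{-Q(\beta)}$ is a positive zero of $d_P(\cdot,\beta)$ for $\beta$ near $1$. It is thus the continuation of the simple zero at $1$, and $Q$ is differentiable there.

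If (2) fails, we may let $\lambda^+(o)\to0$ in (5.1). This gives $Q'(1)=-(1-t)\lambda^+(\mu)$ for both values of $t$, a contradiction. Theorem A is proved. ∎

*Proof of Corollary C.* The SRB measures have entropy bounded below, so there are finitely many [BCS1]. Theorem A applies to each of them.

On a class without an SRB measure, $\sup(h-\lambda^+)<0$. Otherwise Proposition 4.4 and the theorem quoted in §5.A would produce a measure with $h=\lambda^+$. So on such a class the path sums decay exponentially, and its factor of the determinant is holomorphic and nonzero in a disc of radius larger than one.

Nearby periodic points of a block are homoclinically related. Hence only finitely many classes contribute a factor. ∎

## Appendix: Flat tangencies have infinite codimension

We prove Theorem B. The perturbations form a product of cubes, in the spirit of [KH].

**The perturbations.** For each $j\ge j_0$, cover $M$ by $O(4^j)$ discs $B$ of radius $2^{-j}$ and centre $z_B$, in a finite atlas of area-preserving charts. Let $\varphi$ be a bump function equal to $1$ on the disc of radius $2$. Put
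$$S_B(z)=e^{-j^{3/2}}\varphi\big(2^j(z-z_B)\big)\sum_{|\alpha|\le j}\omega_{B,\alpha}(z-z_B)^\alpha,$$
where the $\omega_{B,\alpha}$ are independent and uniform in $[-1,1]$. Let $h_B:(x,y)\mapsto(X,Y)$ be the area-preserving map defined by
$$X=x+\partial_2S_B(x,Y),\qquad y=Y+\partial_1S_B(x,Y).$$
Let $h_\omega$ be the composition of all the $h_B$, applied in order of increasing $j$. It converges in $C^\infty$, and is close to the identity when $j_0$ is large.

Differentiate these equations. A variation $\dot S$ of $S_B$ changes $h_\omega$ by the Hamiltonian vector field of $\dot S\circ\varkappa$. Here $\varkappa$ is the chart $(x,Y)$, transported by the later factors. It differs from the original chart by $o(2^{-j})$ in $C^2$.

**Lemma A.1 (Positive interpolation).** *Let $\gamma_1,\dots,\gamma_m:[0,1]\to\mathbb R^2$ be immersed $C^1$ arcs in the unit disc. Suppose that the direction of each stays within $7^\circ$ of its initial direction, and that $|\gamma_1'|\ge\ell$. For every $k$ there are parameters $y_1,\dots,y_k$ and polynomials $H_1,\dots,H_k$, of degree at most $2km+1$ and with coefficients at most $C(k,m)\ell^{-2km}$, such that for all $i$*
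$$dH_l(\gamma_i'(y_{l'}))=0\ \ (l'\ne l),\qquad dH_l(\gamma_i'(y_l))\ge0,\qquad dH_l(\gamma_1'(y_l))\ge\tfrac12|\gamma_1'(y_l)|.$$

*Proof.* Take the first axis along $\gamma_1'(0)$. Call $i$ *aligned* if $\gamma_i'(0)$ makes an angle at most $45^\circ$ with $\gamma_1'(0)$. If $i$ is not aligned, some unit linear form is at least $c\ell$ on $\gamma_1'-\gamma_i'$. Hence the set of $y$ with $|\gamma_1(y)-\gamma_i(y)|\le c'\ell$ has measure $O(c')$. The same bound holds with any fixed point in place of $\gamma_i(y)$.

So for small $c'=c'(k,m)$ we can choose the $y_l$ with the following property. Among the $km$ points $\gamma_i(y_{l'})$, those within $c'\ell$ of $z_l=\gamma_1(y_l)$ have $l'=l$ and $i$ aligned.

Fix $K$ much larger than $km$. By the pigeonhole principle there is $r\ge c''\ell$, with $Kr\le c'\ell$, such that none of the points is at a distance between $r$ and $Kr$ from $z_l$. Put
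$$H_l(z)=(z-z_l)_1\prod_q\frac{|z-q|^2}{|z_l-q|^2},$$
where $q$ runs over the points farther than $Kr$ from $z_l$. At those points $H_l$ and $dH_l$ vanish. At the remaining points $dH_l=dz_1+O(km/K)$, which is positive on the aligned directions. ∎

*Proof of Theorem B.* Let $e^\Lambda$ bound the derivatives of the maps $(h_\omega\circ f_a)^{\pm1}$, viewed as skew products over the parameters. Fix $0<c<1$. Choose $k$ with
$$(k-d-4)c/3>5\Lambda(d+4)+21\Lambda,\tag{A.1}$$
and put $\epsilon=c/100k$. Fix $m$ and put $\eta=\epsilon/2m$. We show that, for large $N$, the probability that some $f=h_\omega\circ f_a$ has a $(c,\epsilon,m,N)$-tangency is at most $Ce^{-\Lambda N}$. The theorem then follows from the Borel–Cantelli lemma.

**Step 1: normalising the tangency.** Consider such a tangency. Restrict $\gamma$ to a parameter interval of length $e^{-\epsilon N/m}$ containing the parameter of $x$. Then all the iterates in (F1) have length at most $e^{-2\eta N}$, and the arc itself has length at least $e^{-2\epsilon N/m}$.

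For a point $z$ of the arc, let $v_i$ be the image of its unit tangent vector under $Df^i$, and let $J_i>0$ be the Jacobian of $f^i$ at $z$. Both $|v_i|$ and $J_i$ vary along the arc by a bounded factor. Since $|v_i|\le e^{\epsilon N}$, (2.1) and (F2) allow us to decrease $n_\pm$ so that
$$|v_{\pm n_\pm}|^2/J_{\pm n_\pm}\le e^{-2cN/3}.\tag{A.2}$$

**Step 2: the Melnikov sum has rank $k$.** The covectors $\xi_i={\rm area}(\cdot,v_i)/J_i$ satisfy $\xi_i\circ Df=\xi_{i-1}$. Write $\xi^\pm=\xi_{\pm n_\pm}$. Then
$$\xi^+D_zf^{n_+}=\xi^-D_zf^{-n_-}.\tag{A.3}$$
If $z$ is held fixed and $f$ varies by the Hamiltonian field of a function $H$, then
$$\xi^+\big(\dot f^{n_+}(z)\big)-\xi^-\big(\dot f^{-n_-}(z)\big)=\sum_{-n_-<i\le n_+}J_i^{-1}dH(v_i).\tag{A.4}$$
All the coefficients $J_i^{-1}$ are positive. This is where orientation is used.

Choose a disc $B$ containing $x$, whose radius is a small fixed multiple of $e^{-\sqrt N}$ up to a factor $2$. Its amplitude $e^{-j^{3/2}}$ is $e^{-o(N)}$. For variations of $S_B$, condition (F3) leaves at most $m$ terms in (A.4).

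Apply Lemma A.1 to the corresponding arcs, with $\gamma$ as the first arc. We work in the chart $\varkappa$, made isometric at $x$ by a linear map. We obtain points $z_1,\dots,z_k$ on $\gamma$. The variation $H_l$ makes (A.4) vanish at $z_{l'}$ for $l'\ne l$, and makes it at least $1/3$ at $z_l$.

So the linear map from the coefficients of degree at most $2km+1$ to the $k$ sums (A.4) has a right inverse of norm at most $e^{4k\epsilon N+o(N)}$. Choose a $k\times k$ minor of maximal modulus, and call the corresponding coefficients $\lambda\in[-1,1]^k$. By Cramer's rule, this submatrix has an inverse of norm at most $e^{4k\epsilon N+o(N)}$.

**Step 3: a semialgebraic set.** Freeze the coefficients other than $\lambda$. We record the following data:

- the integers $n_\pm$, the disc $B$, and the choice of the $k$ coefficients;
- powers $r_\pm$ of $e$ that bound the lengths of $f^{\pm n_\pm}\gamma$ and are comparable to $|v_{\pm n_\pm}|$;
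- the point $(a,\lambda)$, to precision $e^{-\eta N}/4$;
- the points $f^{iT}x$ for $|iT|\le N$, to the same precision, with $T$ as in Lemma 2.1.

There are at most $9\Lambda/\eta$ orbit points, each with $Ce^{2\eta N}$ possibilities, and $(k+d)\eta\le1$. So there are at most $e^{20\Lambda N}$ choices of data. This exponent does not depend on $k$ or $m$.

For each choice, Lemma 2.1 gives polynomials $R^\pm(z,a,\lambda)$ of bounded degree that approximate $f^{\pm n_\pm}(z)$ within $e^{-20\Lambda N}$ in $C^1$ along the arc. Let $Z$ be the set of $(a,\lambda,z_1,\dots,z_k)$, in a fixed bounded region, with $R^\pm(z_1)$ in a fixed bounded region, for which there are covectors $\xi_l^\pm$ satisfying for all $l$
$$|R^\pm(z_l)-R^\pm(z_1)|\le Cr_\pm,\qquad|\xi_l^\pm|r_\pm\le e^{-cN/2},\qquad|\xi_l^\pm|\le Ce^{3\Lambda N},$$
$$\|DR^\pm(z_l)\|\le Ce^{\Lambda N},\qquad|\xi_l^+D_zR^+(z_l)-\xi_l^-D_zR^-(z_l)|\le e^{-cN},$$
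and such that the matrix with rows $\xi_l^+D_\lambda R^+(z_l)-\xi_l^-D_\lambda R^-(z_l)$ has an inverse of norm at most $e^{5k\epsilon N}$.

The set $Z$ is semialgebraic, with complexity independent of $N$. By (A.2), (A.3) and Step 2, our tangency gives a point of $Z$.

**Step 4: the projection is small.** Let $\bar Z$ be the projection of $Z$ to the $\lambda$ coordinates. Choose a semialgebraic section over $\bar Z$. It is smooth outside a null set. Along it, consider the bounded maps
$$\Psi=\Big(z_l,\ \frac{R^\pm(z_l)-R^\pm(z_1)}{r_\pm}\Big)_{l\le k},\qquad\Xi=\big(a,R^+(z_1),R^-(z_1)\big)\in\mathbb R^{d+4}.$$
Compute the total differential $\xi_l^+dR^+(z_l)-\xi_l^-dR^-(z_l)$ in two ways: by the chain rule, and in terms of $d\Psi$ and $d\Xi$. Solving for $d\lambda$ gives
$$d\lambda=U\,d\Psi+V\,d\Xi,\qquad\|U\|\le e^{-cN/3},\quad\|V\|\le e^{5\Lambda N}.$$
Now take $k$-th exterior powers. At most $d+4$ factors can come from $d\Xi$, so
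$$1\le Ce^{5\Lambda(d+4)N-(k-d-4)cN/3}\,{\rm Jac}(\Psi,\Xi).$$
The map $(\Psi,\Xi)$ is bounded and semialgebraic of bounded complexity, so the integral of its Jacobian is bounded. By (A.1), $|\bar Z|\le Ce^{-21\Lambda N}$. Integrating over the frozen coefficients and summing over the data gives the required bound $Ce^{-\Lambda N}$. ∎
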